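\documentclass[11pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{times}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\def\QQQ{\mathbb{Q}}
\def\UU{\mathcal{U}}
\def\alg{\mathrm{alg}}
\DeclareMathOperator{\nmdeg}{nmdeg}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{ques}[thm]{Question}

\begin{document}

\title[Generic nonlinear equations are strongly minimal]{Generic nonlinear differential equations are strongly minimal: an elementary proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, elementary proof of the theorem of DeVilbiss and Freitag that generic differential equations of sufficiently large degree are strongly minimal. The proof works in every degree $d\geq 2$ and shows that distinct solutions are always independent, which confirms both conjectures of their paper.
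\end{abstract}

\maketitle

\section{Introduction}

Let $\UU$ be a differentially closed field of characteristic zero, let $f$ be a differential polynomial of order $h\geq 1$ in one variable over $\UU$, and write $Z(f)$ for its set of zeros in $\UU$. The set $Z(f)$ is \emph{strongly minimal} when each of its definable subsets is finite or cofinite, with bounds uniform in the parameters. In particular, a solution which satisfies an equation of order less than $h$ over some differential field containing the coefficients of $f$ must be algebraic over that field. Since neither the field nor the degree of the second equation is restricted, the property is usually hard to verify.

Poizat \cite[Question 7]{Poizat} asked whether it holds for sufficiently general nonlinear equations. Following \cite{DF}, call $f$ \emph{generic of order $h$ and degree $d$} if it is a linear combination of all the monomials of degree at most $d$ in $x,x',\ldots,x^{(h)}$, with coefficients that are differentially independent over $\QQQ$. The closest earlier results are the following.

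\begin{enumerate}
\item Jaoui \cite{J1} proved strong minimality for generic planar vector fields of degree at least three with constant coefficients.

\item DeVilbiss and Freitag \cite{DF} proved it for generic $f$ of order $h>1$ and degree $d\geq 2(\nmdeg(p)+1)$. Here $p$ is the generic type of $Z(f)$, and the \emph{degree of nonminimality} $\nmdeg(p)$ is the least length of a Morley sequence in $p$ over which $p$ has a nonalgebraic forking extension, or $0$ if there is none. Their proof passes to differential tangent spaces and solves the resulting linear systems by two nested elimination algorithms. With a bound of Freitag and Moosa \cite{FM} on $\nmdeg(p)$, it covers $d\geq 2(h+2)$.

\item Freitag, Jaoui and Moosa \cite{FJM2} showed that $\nmdeg(p)\leq 2$, using the Zilber dichotomy, binding groups and the classification of $2$-transitive algebraic group actions. The proof in \cite{DF} then covers $d\geq 6$.

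\item Jaoui \cite{J2} used foliation theory to extend (1) to all dimensions and degrees at least two, again for constant coefficients.
\end{enumerate}

\subsection{Approach and results}

We obtain strong minimality from a stronger property which is easier to prove.

\begin{definition}
Solutions $a_1,\ldots,a_n$ of an equation of order $h$ are \emph{independent over} a field $K$ if the $nh$ elements $a_i^{(j)}$, for $1\leq i\leq n$ and $0\leq j<h$, are algebraically independent over $K$.
\end{definition}

\begin{thm}\label{main}
Let $f$ be generic of order $h\geq 1$ and degree $d\geq 2$. Then $Z(f)$ is strongly minimal. Moreover, any finitely many distinct elements of $Z(f)$ are independent over the differential field generated by the coefficients of $f$.
\end{thm}

The two assertions prove Conjectures 1.5 and 1.7 of \cite{DF}, respectively. As $\nmdeg(p)\geq 0$ by definition, the main theorem of that paper is a special case.

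\begin{cor}[{\cite[Theorem 1.3]{DF}}]
If $f$ is generic of order $h>1$ and degree $d\geq 2(\nmdeg(p)+1)$, where $p$ is the generic type of $Z(f)$, then $Z(f)$ is strongly minimal.
\end{cor}

The proof singles out two coefficients and writes the equation as $g(x)=u+vx$. Given distinct solutions $a_1,\ldots,a_n$, adjoin their derivatives of order less than $h$ to the coefficient field of $g$, obtaining a field $E$. A count of transcendence degrees shows that $u$ and $v$ are independent variables over $E$. Each $a_i^{(h)}$ is then an algebraic function of $u+va_i$, and it is not a polynomial because $d\geq 2$. By a Vandermonde determinant, such functions satisfy no affine relation over $E$. But any algebraic relation among the lower derivatives can be differentiated until it becomes such an affine relation.

None of the results (1)--(4) is used, and no stability theory is needed. Several ideas do come from elsewhere. Treating a differentially transcendental coefficient as a variable shared by several solutions is the starting point of \cite{DF}. Viewing $u,v$ as inputs and the lower derivatives as state variables is familiar in algebraic control theory \cite{Fliess}. Lemma \ref{linear} is an algebraic version of the classical argument which separates a sum of ridge functions by directional derivatives \cite{DS,BP}. Finally, it is well known that independence of distinct solutions implies minimality; see \cite{FJM1} for much finer statements. We include a direct proof of the version we need.

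\subsection{Organization}
Section \ref{notation} fixes notation and recalls textbook facts. Section \ref{criterion} reduces strong minimality to the independence of distinct solutions, and Section \ref{generic} proves Theorem \ref{main}. Section \ref{further}, which is not needed for the theorem, discusses geometric triviality and some other equations.

\section{Notation}\label{notation}

We take $(\UU,\delta)$ to be $\aleph_0$-saturated, so that the uniformity in the definition of strong minimality is automatic by compactness. Primes and superscripts $(j)$ always refer to $\delta$. For a differential subfield $k$ of $\UU$, we write $k\{x_1,\ldots,x_n\}$ for the ring of differential polynomials, $k(S)$ for the field generated by a set $S$, and $k\langle S\rangle$ for the differential field generated by $S$. Elements are \emph{differentially independent} over $k$ if they and all their derivatives are algebraically independent over $k$. The algebraic closure $F^{\alg}$ of a subfield $F$ of $\UU$ is taken inside $\UU$.

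From model theory we use only quantifier elimination and Blum's axioms \cite{Marker}. The axioms say that if $f,q\in\UU\{x\}$ are nonzero and $q$ has lower order than $f$, then some zero of $f$ is not a zero of $q$. In particular, $Z(f)$ is infinite when $f$ has positive order.

If $P\in k\{x_1,\ldots,x_n\}$ has order at most $r$ and $j\geq 1$, the chain rule gives
\begin{equation}\label{chain}
\delta^jP=\sum_{i=1}^n\frac{\partial P}{\partial x_i^{(r)}}\,x_i^{(r+j)}+(\text{terms of order less than }r+j).
\end{equation}

In characteristic zero, a derivation of a field extends uniquely to each algebraic extension. Also, if $z\in\UU$ is algebraic over $\QQQ(S)$, then differentiating its minimal equation shows that $z'\in\QQQ(S,\delta S,z)$. This gives:

\begin{fact}\label{closed}
If $S\subseteq\UU$ and $\delta S\subseteq\QQQ(S)^{\alg}$, then $\QQQ(S)^{\alg}$ is a differential field.
\end{fact}

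\section{A sufficient criterion for strong minimality}\label{criterion}

\begin{prop}\label{crit}
Let $f\in\UU\{x\}$ be an irreducible polynomial of order $h\geq 1$. If any finitely many distinct elements of $Z(f)$ are independent over $\QQQ$, then $Z(f)$ is strongly minimal.
\end{prop}

\begin{proof}
By quantifier elimination, it is enough to show that each nonzero $q\in\UU\{x\}$ vanishes on a finite or a cofinite subset of $Z(f)$.

Suppose first that $q$ has order less than $h$, and let $m_1,\ldots,m_n$ be the distinct monomials occurring in $q$. If $q$ vanished at distinct $a_1,\ldots,a_n\in Z(f)$, we would have $\det(m_j(a_i))=0$. But $\det(m_j(x_i))$ is a polynomial over $\QQQ$ of order less than $h$, and it is nonzero because its $n!$ terms are distinct monomials. This contradicts independence, so $q$ has fewer than $n$ zeros in $Z(f)$.

Suppose next that $q$ has order at most $h$ and is not divisible by $f$. By Gauss's lemma, $f$ and $q$ are coprime in $\UU(x,\ldots,x^{(h-1)})[x^{(h)}]$. Clearing denominators in a B\'ezout identity gives a nonzero polynomial $Af+Bq$ of order less than $h$. By the first case, $q$ has finitely many zeros in $Z(f)$. This applies in particular to the separant $s=\partial f/\partial x^{(h)}$.

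For general $q$ we use Ritt's reduction. By \eqref{chain}, $\delta^jf-sx^{(h+j)}$ has order less than $h+j$ for $j\geq 1$. Eliminating the highest derivatives one at a time, we find $e\geq 0$ and a polynomial $R$ of order at most $h$ such that $s^eq=R$ on $Z(f)$. Thus $q$ and $R$ have the same zeros in $Z(f)$, with finitely many exceptions. If $f$ divides $R$, then $R$ vanishes on all of $Z(f)$. Otherwise it has finitely many zeros there, by the second case.
\end{proof}

\section{Strong minimality of generic equations}\label{generic}

Two generic coefficients suffice for independence.

\begin{prop}\label{indep}
Let $k$ be a differential subfield of $\UU$, and let $u,v\in\UU$ be differentially independent over $k$. Let $g\in k\{x\}$ have order $h\geq 1$, and suppose that as a polynomial in $x^{(h)}$ it has degree $d\geq 2$ and leading coefficient in $k$. Then any distinct solutions $a_1,\ldots,a_n$ of
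\[
g(x)=u+vx
\]
are independent over $k\langle u,v\rangle$.
\end{prop}

Fix such solutions, and put
\[
E=k\bigl(a_i^{(j)}:1\leq i\leq n,\ 0\leq j<h\bigr),\qquad b_i=a_i^{(h)}.
\]
The polynomial $g_i(Y)=g(a_i,\ldots,a_i^{(h-1)},Y)\in E[Y]$ has degree $d$, and the equation says that
\begin{equation}\label{top}
g_i(b_i)=u+va_i .
\end{equation}
In particular, $b_i\in E(u,v)^{\alg}$.

\begin{lemma}\label{free}
The elements $u,v,u',v',u'',v'',\ldots$ are algebraically independent over $E$.
\end{lemma}

\begin{proof}
Suppose not, and let $m\geq 0$ be least such that $u,v,\ldots,u^{(m)},v^{(m)}$ are algebraically dependent over $E$. Then one of $u^{(m)},v^{(m)}$ is algebraic over the field generated by $E$ and the other $2m+1$ elements. Say it is $u^{(m)}$; in the other case, exchange $u$ and $v$ in what follows. Let
\[
N=E\bigl(\{u^{(j)}:0\leq j<m\}\cup\{v^{(j)}:j\geq 0\}\bigr)^{\alg}.
\]
This field contains $u,\ldots,u^{(m)}$ and $v$, so by \eqref{top} it contains every $b_i$. It therefore contains the derivatives of the elements of $k$, of the $a_i^{(j)}$ with $j<h$, and of the displayed generators. By Fact \ref{closed}, $N$ is a differential field. Hence $N$ contains $k\langle u,v\rangle$, which has infinite transcendence degree over $k\langle v\rangle$. But by its definition, $N$ has transcendence degree at most $nh+m$ over $k\langle v\rangle$.
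\end{proof}

\begin{lemma}\label{linear}
If $c_1,\ldots,c_n\in E$ and $\sum_i c_ib_i\in E$, then $c_1=\cdots=c_n=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{free}, $E(u,v)$ is a field of rational functions in two variables over $E$. Its partial derivatives $\partial_u$ and $\partial_v$ extend uniquely to $E$-linear derivations of $L=E(u,v)^{\alg}$. The extensions commute, since their bracket is a derivation vanishing on $E(u,v)$. Applying them to \eqref{top} gives
\[
\frac{dg_i}{dY}(b_i)\,\partial_ub_i=1,\qquad \frac{dg_i}{dY}(b_i)\,\partial_vb_i=a_i,
\]
and so $\partial_vb_i=a_i\,\partial_ub_i$. Now apply $\partial_u^{\,n-j}\partial_v^{\,j}$ to $\sum_i c_ib_i$. Since $a_i,c_i\in E$, we obtain
\[
\sum_{i=1}^n a_i^{\,j}\,c_i\,\partial_u^{\,n}b_i=0\qquad(0\leq j<n).
\]
The $a_i$ are distinct, so the Vandermonde matrix $(a_i^{\,j})$ is invertible. Hence $c_i\,\partial_u^{\,n}b_i=0$ for each $i$.

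It remains to show that $\partial_u^{\,n}b_i\neq 0$. The kernel of $\partial_u$ in $L$ is a field $C$ containing $E(v)$, and $u$ is transcendental over $C$ because $\partial_uu=1$. If $\partial_u^{\,n}b_i=0$, then integrating $n$ times gives $b_i=Q(u)$ for some $Q\in C[T]$. By \eqref{top}, $g_i(Q(T))=T+va_i$ in $C[T]$. Comparing degrees gives $d\cdot\deg Q=1$, which is impossible as $d\geq 2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{indep}]
Suppose that some nonzero $P\in k\{x_1,\ldots,x_n\}$ of order less than $h$ vanishes at $\bar a=(a_1,\ldots,a_n)$. Choose such a $P$ of least total degree. Clearly $P\notin k$; let $r$ be its order. The elements
\[
c_i=\frac{\partial P}{\partial x_i^{(r)}}(\bar a)\in E
\]
are not all zero, by minimality of the degree. By \eqref{chain}, the equation $(\delta^{h-r}P)(\bar a)=0$ gives $\sum_i c_ib_i\in E$, contradicting Lemma \ref{linear}.

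So the $a_i^{(j)}$ with $j<h$ are algebraically independent over $k$. By Lemma \ref{free}, they form an algebraically independent family over $k$ together with $u,v,u',v',\ldots$. They are therefore algebraically independent over $k\langle u,v\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $-u$ be the constant term of $f$, let $-v$ be the coefficient of $x$, and let $k$ be the differential field generated by the other coefficients. Then $f=g-u-vx$, where $g\in k\{x\}$ has total degree $d$ and contains the monomial $(x^{(h)})^d$. So Proposition \ref{indep} applies, and gives the independence assertion.

Strong minimality follows from Proposition \ref{crit} and the standard fact that a generic polynomial in at least two variables is absolutely irreducible. To recall the reason, fix $0<e<d$ and work in the projective space of polynomials of degree at most $d$ in $x,\ldots,x^{(h)}$. The products $AB$ with $\deg A\leq e$ and $\deg B\leq d-e$ form a Zariski closed subset defined over $\QQQ$, being the image of a product of projective spaces. This subset omits the irreducible polynomial $(x^{(h)})^d-x$. So it also omits $f$, whose coefficients are algebraically independent over $\QQQ$.
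\end{proof}

\section{Geometric triviality and further equations}\label{further}

By Theorem \ref{main}, no solution of a generic equation of degree $d\geq 2$ is algebraic over the differential field generated by the coefficients and the other solutions. Thus $Z(f)$ is geometrically trivial. The bound on $d$ is sharp: for $d=1$ the solutions form an affine space of dimension $h$ over the constants, which is not strongly minimal when $h>1$.

Lemma \ref{linear} needs the equation to be nonlinear in its highest derivative. Apart from their main theorem, DeVilbiss and Freitag prove strong minimality for one family which is linear in the highest derivative \cite[Theorem 4.1]{DF}. For that family the lemma can be replaced by a Lie bracket computation of the kind used in control theory.

\begin{example}
Let $\alpha,\alpha_1,\ldots,\alpha_e$ be differentially independent over $\QQQ$. We show that
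\[
x''+\sum_{i=1}^e\alpha_ix^i=\alpha
\]
is strongly minimal for $e\geq 2$; the result in \cite{DF} assumes $e\geq 8$. Write the equation as $x''=g(x)+u_0+u_1x+u_2x^2$, where $g\in k[x]$ and $k=\QQQ\langle\alpha_3,\ldots,\alpha_e\rangle$. Take distinct solutions $a_1,\ldots,a_n$, and put $E=k(\bar a,\bar a')$.

As in Lemma \ref{free}, the $u_j$ are algebraically independent over $E$. Indeed, suppose one of them is algebraic over $E$ and the other two, and let $F$ be the differential field generated over $k$ by those two. By Fact \ref{closed}, $F(\bar a,\bar a')^{\alg}$ is a differential field. It contains all three $u_j$ and has finite transcendence degree over $F$, which is impossible.

Let $I\subset k[x_1,\ldots,x_n,y_1,\ldots,y_n]$ be the ideal of polynomials vanishing at $(\bar a,\bar a')$. Let $D$ be the derivation of this ring which extends $\delta$ on $k$ and satisfies $Dx_i=y_i$ and $Dy_i=g(x_i)$. Put $A_j=\sum_i x_i^j\,\partial/\partial y_i$. For $P\in I$, differentiating $P(\bar a,\bar a')=0$ shows that
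\[
DP+u_0A_0P+u_1A_1P+u_2A_2P
\]
vanishes at $(\bar a,\bar a')$. Hence $I$ is stable under $D,A_0,A_1,A_2$. Since $[A_2,[D,A_j]]=(j+2)A_{j+1}$, it is stable under every $A_j$. Inverting the Vandermonde matrix $(a_i^{\,j})$ shows that $I$ is stable under each $\partial/\partial y_i$, and then also under $[\partial/\partial y_i,D]=\partial/\partial x_i$. A proper ideal which is stable under all partial derivatives is zero. The equation is irreducible, being monic and linear in $x''$, so Proposition \ref{crit} applies.
\end{example}

The term $vx$ cannot simply be dropped from Proposition \ref{indep}. For example, the solutions of $(x'')^2=u$ can be translated by constants, so they are not independent and do not form a strongly minimal set.

\begin{ques}
Let $u$ be differentially transcendental over $k$. For which $g\in k\{x\}$ are distinct solutions of $g(x)=u$ always independent over $k\langle u\rangle$?
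\end{ques}

\end{document}
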